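\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[A converse to the index theorem]{A converse to the equivariant and basic index theorems for Dirac operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

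\begin{abstract}
We determine the possible kernels of the basic Dirac operator of a Riemannian foliation, and the possible multiplicities of harmonic spinors on a manifold with an action of a compact connected Lie group. If the principal isotropy is trivial, the transverse dimension is at least three, and the orbit space has dimension at least two, then the index is the only restriction. Every module representing the index is the kernel for some invariant metric, and the smallest one is the kernel for a generic invariant metric. As an application, a spin manifold of dimension at least three with a nontrivial torus action, other than a torus, has an invariant metric without harmonic spinors if and only if its $\alpha$-invariant vanishes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let a compact Lie group $G$ act on a closed, connected spin manifold of even dimension, and let $D^{\pm}$ be the two halves of the Dirac operator with coefficients in an equivariant Hermitian bundle. An irreducible representation $\rho$ occurs in $\ker D^{\pm}$ with some multiplicity $a_{\rho}^{\pm}$. These numbers depend on the choice of an invariant metric and connection, but the index multiplicity
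\[
\ind^{\rho}(D)=a_{\rho}^{+}-a_{\rho}^{-}
\]
does not. Likewise, the basic Dirac operator of a Riemannian foliation has a kernel and cokernel of finite dimensions $a^{\pm}$, whose difference is the basic index (\cite{EK}, \cite{GK}).

The problem of computing these differences goes back to Atiyah \cite{A} and El Kacimi \cite{EK}. Br\"uning, Kamber and Richardson express them as sums over the strata, with eta invariants of the normal spheres as coefficients (\cite{BKR}, \cite{BKR2}). Other formulas are due to Gorokhovsky and Lott \cite{GL} for abelian Molino sheaves and to Paradan and Vergne \cite{PV} for connected groups. In this paper we ask how much the index says about the kernel itself. There could be further invariants, attached for instance to the singular strata, that force additional solutions or limit their number.

Our main theorem (Theorem \ref{MainTheorem}) says that there are none, under the assumptions described below. As the metric and connection vary, the pairs $(a_{\rho}^{+},a_{\rho}^{-})$ that occur are exactly the solutions of
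\[
a^{+}-a^{-}=\ind^{\rho}(D),\qquad a^{\pm}\in\mathbb{Z}_{\geq 0},
\]
and for generic data
\[
a_{\rho}^{\pm}=\max\{\pm\ind^{\rho}(D),0\}\quad\text{for every }\rho .
\]
The same is true of the basic Dirac operator. Thus the index formulas just mentioned generically compute the kernel. The theorem also applies to the untwisted operator in every dimension $n\geq 3$. In that case only the metric varies, and the index takes values in real $K$-theory.

Without a group or a foliation, the question was raised by Hitchin \cite{Hi}. Ammann, Dahl and Humbert \cite{ADH}, following Maier \cite{Ma} and B\"ar and Dahl \cite{BD}, proved that a generic metric has no more harmonic spinors than the index requires. In the other direction, Hitchin \cite{Hi}, B\"ar \cite{Ba}, and Crowley, Schick and Steimle \cite{CSS} produced metrics with a nonzero harmonic spinor. For the foliation by points, our theorem contains these existence statements in dimensions $n\geq 3$ and shows that the kernel can be arbitrarily large. The proof in \cite{ADH} rests on surgery and on the structure of spin bordism, and we know of no substitute for these tools when the leaves are not closed. For foliations, Habib and Richardson \cite{HR} showed that the basic Dirac spectrum depends on the bundle-like metric only through its transverse part, which is the part that we vary.

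The proof takes place over a small ball in the principal stratum of the orbit space, and has three steps. First, we show that a rapidly oscillating metric acts on spinors like a potential, and that all potentials compatible with the symmetries arise in this way. An invariant metric cannot oscillate along the orbits, but two transverse directions turn out to be enough. Second, we show that potentials control the kernel completely. This need not be true to first order, and we use the singularity of the Green kernel to prove it to second order. Third, we insert an explicit potential with many zero modes into a long neck.

Several ideas come from other subjects. The production of brackets by fast oscillation is familiar from ordinary differential equations \cite{KJ}. The passage from approximate to exact multiplicities follows Colin de Verdi\`ere \cite{CdV}. The study of the leading Taylor term of a sum of products of solutions is modeled on the treatment of Petri's condition by Wendl \cite{We} and by Doan and Walpuski \cite{DW}. The second order openness criterion is taken from Agrachev and Sachkov \cite{AS}, and the gluing device in Section \ref{CylinderSection} from Bunke \cite{Bu}.

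We assume that $G$ is connected, that the principal isotropy is trivial (Definition \ref{FreeDefinition}), that the dimension of the manifold or the codimension of the foliation is at least three, and that the orbit space has dimension at least two. None of the last three assumptions can be dropped; see Section \ref{SharpSection}. For group actions, the generic statement concerns all representations at once, but we prescribe the multiplicities of only finitely many at a time.

The paper is organized as follows. Section \ref{PrincipalSection} fixes notation and gives the local form of the operator. The three steps are carried out in Sections \ref{OscillationSection}, \ref{KernelSection} and \ref{CylinderSection}, and the main theorem is stated and proved in Section \ref{MainSection}. Section \ref{ExamplesSection} contains applications and examples. An algebraic lemma on monogenic polynomials is proved in the appendix.

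\section{Dirac operators on the principal stratum}\label{PrincipalSection}

\subsection{Foliations and group actions}

We treat two situations together. In both, $M$ is closed and connected.
\begin{itemize}
\item[(F)] $M$ carries a Riemannian foliation of codimension $n$, whose normal bundle $Q$ has a spin structure. The word \emph{invariant} means basic, \emph{orbit} means leaf closure, and $q$ is the codimension of a generic orbit.
\item[(G)] $M$ is a spin manifold of dimension $n$, and a compact connected Lie group $G$ acts on $M$ and on its spin structure. Here $Q=TM$ and $q=\dim M/G$.
\end{itemize}
Let $W$ be either the trivial real line bundle with the trivial connection (the \emph{untwisted} case), or a foliated, respectively equivariant, Hermitian bundle that admits an invariant unitary connection (the \emph{twisted} case). A \textbf{geometry} is an invariant metric on $Q$, together with an invariant unitary connection on $W$ in the twisted case.

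Let $\Cl$ be the real Clifford algebra with generators $e_{1},\dots,e_{n}$, where $e_{a}^{2}=-1$ and $e_{a}^{\ast}=-e_{a}$. A monomial $e_{I}$ is symmetric if $|I|\equiv 0,3\pmod 4$ and is skew otherwise. Let $S$ be the graded spinor bundle with fiber $\Cl$, on which $\Cl$ acts from the right (see \cite[II.7]{LM}).

\begin{definition}\label{FreeDefinition}
In case (F), the data are \textbf{generically free} if the spin frame bundle and the frame bundle of $W$ have basic sections over some nonempty saturated open set. In case (G), they are \textbf{generically free} if the isotropy group of some point is finite, acts trivially on $M$, and acts by scalars on $W$.
\end{definition}

Thus an action with a free orbit is generically free, and it remains so if $G$ must be replaced by a double cover to act on spinors. \emph{Until Section \ref{ExamplesSection} we assume that the data are generically free, that $n\geq 3$, and that $q\geq 2$.}

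In case (G), fix a finite set $R$ of inequivalent irreducible representations $(\rho,V_{\rho})$ that occur in $\Gamma(S\otimes W)$. We take them real in the untwisted case and complex in the twisted case. Put $V_{R}=\bigoplus_{\rho\in R}V_{\rho}^{\ast}$ and $\mathbb{K}=\mathrm{End}_{G}(V_{R})$. In case (F), let $R$ have one element, and let $V_{R}=\mathbb{K}$ be $\R$ in the untwisted case and $\mathbb{C}$ in the twisted case.

Let $\cH$ and $\cH^{1}$ be the spaces of invariant sections of $S\otimes W\otimes V_{R}$ of class $L^{2}$ and $H^{1}$. A geometry determines a Dirac operator $D$ on $\cH$. In case (F) this is the basic Dirac operator, including the mean curvature term that makes it symmetric \cite{HR}. In both cases $D$ is self-adjoint with domain $\cH^{1}$ and has compact resolvent (see \cite{EK}, \cite{GK}).

\subsection{Modules and the index}

By a \emph{module} we mean a finite-dimensional graded module over $\Cl^{\mathrm{op}}\otimes\mathbb{K}$ with a compatible inner product. It splits as $K=\bigoplus_{\rho\in R}K_{\rho}$. We call an operator \textbf{admissible} if it is self-adjoint and odd and commutes with $\mathbb{K}$ and with the right action of $\Cl$. Thus $D$ is admissible, and $\ker D$ is a module. Let $\cE(K)$ be the space of admissible endomorphisms of $K$.

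A module $K$ is \emph{neutral} if $\cE(K)$ contains an invertible element, that is, if the Clifford action extends to one more generator. The \textbf{index} of a module is its class in the Grothendieck group modulo neutral modules. The index of $\ker D$ is denoted $\ind(D)$. It does not change under a change of geometry or the addition of a bounded admissible operator (\cite{ABS}, \cite[III.10]{LM}). In the twisted case with $n$ even, it is the basic index or the list of index multiplicities $\ind^{\rho}(D)$. In the untwisted case (F), it is the basic $\alpha$-invariant in $KO^{-n}(\mathrm{pt})$.

\begin{lemma}\label{ModuleLemma}
Suppose that $K$ and $K'$ have the same index and that $\dim K_{\rho}\geq\dim K'_{\rho}$ for all $\rho\in R$. Then $K'\cong\ker s$ for some $s\in\cE(K)$.
\end{lemma}

\begin{proof}
We may assume that $\mathbb{K}$ is $\R$, $\mathbb{C}$ or $\mathbb{H}$. There are then one or two irreducible modules. If there are two, they differ by a change of parity, and a module is neutral exactly when it contains them equally often. If there is one, then either all modules are neutral, or exactly those of even length are. In each case $K$ is the sum of $K'$ and a neutral module.
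\end{proof}

In particular, there is a unique smallest module with a given index. We call it \textbf{minimal}.

\subsection{The local form of the operator}

Over a small ball $U\subset\R^{q}$ in the principal stratum of the orbit space, the orbits are the fibers of a submersion (see \cite{Mo} for case (F)). By generic freeness, $Q$ has an invariant frame over $U$, and invariant sections are identified with functions $U\rightarrow\Cl\otimes V$. Here $V=W_{0}\otimes V_{R}$, and $W_{0}$ is a fiber of $W$. We may choose the frame so that its first $q$ members act on these functions as the coordinate derivatives. The remaining members are tangent to the orbits and act by constant skew endomorphisms $\beta_{q+1},\dots,\beta_{n}$ of $V$. In case (F) the $\beta_{a}$ vanish, and in case (G) they span the image of the Lie algebra of $G$.

Let $\mathfrak{b}$ be the real span of the $\beta_{a}$ and, in the twisted case, of $\mathfrak{u}(W_{0})$. Let $\cB$ be the unital algebra generated by $\mathfrak{b}$. Since $G$ is connected, the commutant of $\cB$ in $\mathrm{End}_{\R}(V)$ is $\mathbb{K}$. Hence the commutant of $\Cl^{\mathrm{op}}\otimes\mathbb{K}$ on $\Cl\otimes V$ is
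\[
\mathcal{A}=\Cl\otimes\cB ,
\]
acting from the left. Let $\cP\subset\mathcal{A}$ be the space of odd symmetric elements. It is spanned by the $e_{I}b$ with $|I|\equiv 3\pmod 4$ and $b$ symmetric, or with $|I|\equiv 1\pmod 4$ and $b$ skew.

We now pass to a neck inside $U$. Embed $\mathbb{T}^{q-1}=(\R/2\pi\mathbb{Z})^{q-1}$ in $U$ as the boundary of a tubular neighborhood of a torus $\mathbb{T}^{q-2}$. Identify a collar of it with
\[
N=(-L-1,L+1)\times\mathbb{T}^{q-1},
\]
with coordinates $x_{1},\dots,x_{q}$. Different values of $L\geq 1$ are obtained by reparametrizing the middle of a fixed collar. Changing the first $q$ members of the frame by the Jacobian matrix gives an invariant frame $X_{1},\dots,X_{n}$ over $N$. It acts by $X_{i}=\partial_{i}$ for $i\leq q$ and by $X_{a}=\beta_{a}$ for $a>q$.

This frame turns once along a meridian circle, so it does not lift to the spin structure there. After a linear change of coordinates on the torus, invariant sections over $N$ therefore become functions with values in $\Cl\otimes V$ that are antiperiodic in $x_{2}$ and periodic in $x_{3},\dots,x_{q}$. We always multiply these functions by the square root of the volume density, so that the $L^{2}$ norm is taken with respect to $dx$.

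Consider a geometry with orthonormal frame $E_{a}=\sum_{b}A_{ab}(x)X_{b}$ over $N$, homotopic to the frame $X$, and with connection form $\theta$. Write $[E_{a},E_{b}]=\sum_{c}c_{abc}E_{c}$. Then
\begin{equation}\label{LocalForm}
D=\sum_{a}e_{a}\Bigl(E_{a}+\tfrac12\sum_{i\leq q}\partial_{i}A_{ai}+\theta(E_{a})\Bigr)+\tau,
\qquad
\tau=\tfrac18\sum_{a,b,c\text{ distinct}}c_{abc}\,e_{a}e_{b}e_{c}.
\end{equation}
Indeed, the cubic term $\tau$ comes from the Koszul formula. The rest of the spin connection, the mean curvature and the density contribute Clifford multiplication by a real vector. That is a skew operator, so it is determined by the symmetry of $D$.

Fix a geometry for which $X$ is orthonormal and $\theta=0$ over $N$, and which is independent of $L$ outside $|x_{1}|\leq L$. On $N$, its Dirac operator $D_{L}$ differs from
\[
\cD=\sum_{i\leq q}e_{i}\partial_{i}
\]
by a function with values in $\cP$. A \textbf{potential} is an element of $C_{c}^{\infty}(N,\cP)$. By subtracting a potential from $D_{L}$, we obtain an admissible operator $T_{L}$ that equals $\cD$ on $|x_{1}|\leq L$ and is independent of $L$ elsewhere. Antiperiodicity gives
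\begin{equation}\label{Gap}
\|\cD\psi\|\geq\tfrac12\|\psi\|\qquad\text{on }\R\times\mathbb{T}^{q-1}.
\end{equation}

\begin{lemma}\label{RankLemma}
The spectral projection $\Pi_{L}$ of $T_{L}$ for the interval $(-\frac14,\frac14)$ has rank at most a constant $C$, for all large $L$.
\end{lemma}

\begin{proof}
Choose functions of $x_{1}$ with $\chi_{1}^{2}+\chi_{2}^{2}=1$ and $\chi_{1}'^{\,2}+\chi_{2}'^{\,2}\leq\frac18$. We take $\chi_{1}$ supported in $|x_{1}|<L$ and $\chi_{2}=0$ for $|x_{1}|<L-L_{0}$, with $L_{0}$ fixed. Then $\chi_{2}\psi$ may be regarded as a section for the fixed operator $T_{L_{0}+1}$. After imposing $C$ linear conditions on $\psi$, with $C$ independent of $L$, we have $\|T_{L}\chi_{2}\psi\|\geq\frac12\|\chi_{2}\psi\|$. By (\ref{Gap}),
\[
\|T_{L}\psi\|^{2}\geq\|T_{L}\chi_{1}\psi\|^{2}+\|T_{L}\chi_{2}\psi\|^{2}-\tfrac18\|\psi\|^{2}\geq\tfrac18\|\psi\|^{2}. \qedhere
\]
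\end{proof}

For any potential $Z$, an element of $\ker(T_{L}+Z)$ solves a Dirac equation with smooth lower order terms, on $M$ in case (G) and on local transversals in case (F). By Aronszajn's theorem \cite{Ar}, it is zero if it vanishes on an open subset of $N$. We refer to this as unique continuation.

\section{Oscillating metrics}\label{OscillationSection}

In this section $L$ is fixed. We deform the frame and the connection only over compact subsets of $N$, so that by (\ref{LocalForm}) all the Dirac operators act on the same space $\cH$. Resolvents are taken on its complexification.

\begin{definition}
A subspace $\cV\subset\cP$ is \textbf{attainable} if it has the following property. Let $Z(s)$ be a continuous family of $\cV$-valued potentials, with compact metric parameter space and with supports in a fixed compact set. Then there are continuous families of geometries whose Dirac operators converge to $D_{L}+Z(s)$ in the norm resolvent sense, uniformly in $s$.
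\end{definition}

\subsection{A convergence criterion}

\begin{lemma}\label{ConvergenceLemma}
Let $T$ and $T_{\lambda}$ be self-adjoint operators with domain $\cH^{1}$. Let $U_{\lambda}$ be bounded operators that preserve $\cH^{1}$ and tend to $1$ in norm on $\cH$. Suppose that
\[
T_{\lambda}U_{\lambda}=T+Z_{\lambda}+R_{\lambda},
\]
where the $Z_{\lambda}$ are uniformly bounded on $\cH$ and tend weakly to zero, and where $\|R_{\lambda}\|_{\cH^{1}\rightarrow\cH}\rightarrow 0$. Then $(T_{\lambda}-i)^{-1}\rightarrow(T-i)^{-1}$ in norm.
\end{lemma}

\begin{proof}
Put $\mathcal{R}=(T-i)^{-1}$. Then $(T_{\lambda}-i)U_{\lambda}\mathcal{R}=1+Y_{\lambda}$, where $Y_{\lambda}=Z_{\lambda}\mathcal{R}+o(1)$ in norm. Since $\mathcal{R}$ is compact, $\|\mathcal{R}Z_{\lambda}\mathcal{R}\|\rightarrow 0$. Hence $\mathcal{R}Y_{\lambda}$ and $Y_{\lambda}^{2}$ tend to zero in norm, and $1+Y_{\lambda}$ has a uniformly bounded inverse for large $\lambda$. Therefore
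\[
(T_{\lambda}-i)^{-1}=U_{\lambda}\bigl(\mathcal{R}-\mathcal{R}Y_{\lambda}(1+Y_{\lambda})^{-1}\bigr)\longrightarrow\mathcal{R}. \qedhere
\]
\end{proof}

The constructions below depend continuously on $s$, and the hypotheses of the lemma hold along every convergent sequence of parameters. The convergence is therefore uniform, and we suppress $s$. The frequency $\lambda$ runs through the positive integers. The letter $\chi$ denotes a cutoff function on $N$ that equals $1$ on the supports of the given potentials.

\subsection{Potentials produced by the frame}

\begin{lemma}\label{FrameLemma}
Let $\cV_{1}$ be spanned by the elements $e_{i}e_{b}e_{c}$ and $e_{i}\beta$, where $i\leq q$, the indices $i,b,c$ are distinct, and $\beta\in\mathfrak{b}$. Then $\cV_{1}$ is attainable.
\end{lemma}

\begin{proof}
Let $Z$ be a $\cV_{1}$-valued potential. Write its part of Clifford degree one as $\sum_{i\leq q}e_{i}(\sum_{b>q}C_{ib}\beta_{b}+\theta_{i})$, with $\theta_{i}$ in $\mathfrak{u}(W_{0})$ in the twisted case and zero otherwise. Pass to the frame
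\[
X_{i}'=X_{i}+\sum_{b>q}C_{ib}X_{b}\quad(i\leq q),\qquad X_{b}'=X_{b}\quad(b>q),
\]
and to the connection with $\theta(X_{i}')=\theta_{i}$ and $\theta(X_{b}')=0$. The functions $c_{abc}$ with $a,b,c>q$ are unchanged. By (\ref{LocalForm}), the new Dirac operator $D'$ satisfies
\[
D_{L}+Z=D'+\sum_{\nu=1}^{r}f_{\nu}\,e_{i_{\nu}}e_{b_{\nu}}e_{c_{\nu}},
\]
where $i_{\nu}\leq q$, the indices $i_{\nu},b_{\nu},c_{\nu}$ are distinct, and $f_{\nu}\in C_{c}^{\infty}(N)$.

Let $A_{\nu}$ and $B_{\nu}$ be the symmetric $n\times n$ matrices with blocks
$\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$
in the rows and columns $b_{\nu},c_{\nu}$, and with zeros elsewhere. Put
\[
\Sigma=\lambda^{-1/2}\sum_{\nu}\Bigl(\frac{2f_{\nu}}{\nu}A_{\nu}\cos(\nu\lambda x_{i_{\nu}})+\chi B_{\nu}\sin(\nu\lambda x_{i_{\nu}})\Bigr),
\]
and declare the frame $E=e^{\Sigma}X'$ to be orthonormal. We compare its Dirac operator with $D'$, using (\ref{LocalForm}).

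The operators $E_{a}+\theta(E_{a})$ change by $O(\lambda^{-1/2})$ as maps $\cH^{1}\rightarrow\cH$. The column $i_{\nu}$ of $A_{\nu}$ and $B_{\nu}$ is zero, so $\sum_{i}\partial_{i}(e^{\Sigma})_{ai}$ stays bounded. It tends weakly to zero because $e^{\Sigma}\rightarrow 1$ uniformly. Up to $O(\lambda^{-1/2})$, the change in $\tau$ is
\[
\tfrac14\sum_{a,b,c\text{ distinct}}\ \sum_{i\leq q}(e^{\Sigma})_{ai}\bigl((\partial_{i}e^{\Sigma})e^{-\Sigma}\bigr)_{bc}\,e_{a}e_{b}e_{c}.
\]
Now $(\partial_{i}e^{\Sigma})e^{-\Sigma}=\partial_{i}\Sigma+\frac12[\Sigma,\partial_{i}\Sigma]+O(\lambda^{-1/2})$, and the symmetric matrix $\partial_{i}\Sigma$ contributes nothing. The commutator is bounded and tends weakly to $\sum_{\nu:\,i_{\nu}=i}2f_{\nu}[A_{\nu},B_{\nu}]$. Hence the change in $\tau$ is bounded and tends weakly to $\sum_{\nu}f_{\nu}e_{i_{\nu}}e_{b_{\nu}}e_{c_{\nu}}$. Lemma \ref{ConvergenceLemma} applies with $U_{\lambda}=1$.
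\end{proof}

\subsection{Brackets of potentials}

For $A,B\in\cP$, the element
\[
\{A,B\}_{a}=Ae_{a}B-Be_{a}A
\]
is twice the symmetric part of $Ae_{a}B$, so it lies in $\cP$.

\begin{lemma}\label{BracketLemma}
If $\cV$ is attainable, $A,B\in\cV$, and $i\leq q$, then $\cV+\R\{A,B\}_{i}$ is attainable.
\end{lemma}

\begin{proof}
Let $Z$ be a $\cV$-valued potential, and let $f\in C_{c}^{\infty}(N)$. Put
\[
F=fA\cos\lambda x_{i}+\chi B\sin\lambda x_{i},\qquad
H=e_{i}(fA\sin\lambda x_{i}-\chi B\cos\lambda x_{i}).
\]
Since $\cD H=-\lambda F+O(1)$, we have
\[
(D_{L}+Z+\lambda^{1/2}F)(1+\lambda^{-1/2}H)=D_{L}+Z+FH+O(\lambda^{-1/2})
\]
as maps $\cH^{1}\rightarrow\cH$. The function $FH$ is bounded and tends weakly to $-\frac12 f\{A,B\}_{i}$. By Lemma \ref{ConvergenceLemma}, the operators $D_{L}+Z+\lambda^{1/2}F$ converge to $D_{L}+Z-\frac12 f\{A,B\}_{i}$. For each $\lambda$, the potential $Z+\lambda^{1/2}F$ has values in $\cV$.
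\end{proof}

\begin{theorem}\label{ApproximationTheorem}
(Approximation Theorem) The whole space $\cP$ is attainable.
\end{theorem}

\begin{proof}
By the last two lemmas, there is an attainable space $\cV\supset\cV_{1}$ that is closed under $\{\,,\}_{1}$ and $\{\,,\}_{2}$. For distinct $i,b,c$ we have
\[
\{e_{i}e_{b}e_{c},B\}_{i}=-[e_{b}e_{c},B].
\]
Thus $\cV$ is invariant under the infinitesimal rotations that fix $e_{1}$ and under those that fix $e_{2}$. These generate $\mathfrak{so}(n)$, since $n\geq 3$. Hence $\cV$ is invariant under $\mathrm{Spin}(n)$, and it is closed under $\{\,,\}_{a}$ for every $a\leq n$.

Let $\omega=e_{1}e_{2}e_{3}$, which commutes with $e_{1},e_{2},e_{3}$. Put
\[
\cB_{1}=\{b\in\cB:e_{1}b\in\cV\},\qquad\cB_{3}=\{t\in\cB:\omega t\in\cV\}.
\]
Then $\mathfrak{b}\subset\cB_{1}$ and $1\in\cB_{3}$. For $b,b'\in\cB_{1}$ and $t\in\cB_{3}$,
\begin{align*}
\{e_{1}b,e_{1}b'\}_{1}&=-e_{1}(bb'-b'b), & \{e_{1}b,e_{3}b'\}_{2}&=\omega(bb'+b'b),\\
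\{e_{1}b,\omega t\}_{1}&=-\omega(bt-tb), & \{e_{1}b,\omega t\}_{2}&=-e_{3}(bt+tb).
\end{align*}
So $\cB_{1}+\cB_{3}$ is stable under left multiplication by $\mathfrak{b}$, and it equals $\cB$. This shows that $\cV$ contains all elements of $\cP$ of Clifford degree one or three.

Finally, suppose that $e_{I}b\in\cV$ and that $I$, $\{a\}$, $J$ are disjoint, with $|J|=3$. Then $e_{I}e_{a}e_{J}b$ is symmetric, so it equals $\frac12\{e_{I}b,e_{J}\}_{a}$. Induction on the degree gives $\cV=\cP$.
\end{proof}

\section{Deformations of the kernel}\label{KernelSection}

\subsection{Reduction to finite dimensions}

In this section $T$ is an admissible operator, either on $\cH$ or on the cylinder $\R\times\mathbb{T}^{q-1}$. We assume that its kernel $K$ is finite-dimensional and that it has no nonzero spectrum in some interval $[-2\delta,2\delta]$. We also assume that there is a coordinate ball $O$ with two properties: on $O$ the operator $T$ is the sum of $\cD$ and a real analytic function with values in $\cP$, and no nonzero element of $K$ vanishes on an open subset of $O$.

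Let $\Pi$ be the projection onto $K$. Let $\mathcal{G}$ be the operator that vanishes on $K$ and inverts $T$ on $K^{\perp}$. For an admissible operator $T'$ close to $T$ in the norm resolvent sense, let $\Pi'$ be its spectral projection for $(-\delta,\delta)$. Then $u=\Pi'(\Pi\Pi'\Pi)^{-1/2}$ is an isometry of modules from $K$ onto the range of $\Pi'$. Define
\[
\Theta(T')=u^{\ast}T'u\in\cE(K).
\]
The map $\Theta$ is continuous in the norm resolvent topology, and
\begin{equation}\label{KernelTheta}
\ker T'\cong\ker\Theta(T').
\end{equation}
For bounded admissible $Y$, it depends smoothly on $Y$. From $u=\Pi-\mathcal{G}Y\Pi+O(\|Y\|^{2})$ we obtain
\begin{equation}\label{Expansion}
\Theta(T+Y)=\Phi_{1}(Y)-\Phi_{2}(Y)+O(\|Y\|^{3}),
\end{equation}
where $\Phi_{1}(Y)=\Pi Y\Pi$ and $\Phi_{2}(Y)=\Pi Y\mathcal{G}Y\Pi$. We consider these maps on $C_{c}^{\infty}(O,\cP)$. The linear map $\Phi_{1}$ need not be onto $\cE(K)$, because products of elements of $K$ may satisfy pointwise linear relations.

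\subsection{The second variation}

\begin{lemma}\label{IndefiniteLemma}
Let $J\in\cE(K)$ be nonzero and orthogonal to the range of $\Phi_{1}$. Then the quadratic form $\tr(J\Phi_{2}(Y))$ is positive definite on subspaces of $C_{c}^{\infty}(O,\cP)$ of arbitrarily large dimension.
\end{lemma}

\begin{proof}
Let $P(x,y)$ be the integral kernel of $J\Pi$ on $O\times O$. It is real analytic, it takes values in the odd part of $\mathcal{A}$, and $P(y,x)=P(x,y)^{\ast}$. It is not identically zero, since $K$ restricts injectively to $O$. The hypothesis says that $\int\tr(Y(x)P(x,x))\,dx=0$ for all $Y$, so $P$ vanishes on the diagonal.

Let $m\geq 1$ be the order of vanishing of $P$ along the diagonal. Choose $x_{0}\in O$ such that
\[
P(x_{0}+v,x_{0})=p(v)+O(|v|^{m+1}),
\]
with $p$ a nonzero homogeneous polynomial of degree $m$. The lowest order term of the equation $TP(\cdot,x_{0})=0$ gives $\cD p=0$, and the symmetry of $P$ gives $p(v)^{\ast}=p(-v)$.

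We have
\[
\tr(J\Phi_{2}(Y))=\iint\tr\bigl(Y(x)\mathcal{G}(x,y)Y(y)P(y,x)\bigr)\,dx\,dy .
\]
On $O$, the operator $\mathcal{G}$ is classical pseudodifferential of order $-1$. The leading term of its kernel is a nonzero multiple of $v/|v|^{q}$, where $v=y-x$ is identified with $\sum v_{i}e_{i}$. Hence our form is $\langle\Psi Y,Y\rangle$ for a symmetric pseudodifferential operator $\Psi$ of order $-1-m$ on $\cP$-valued functions. Up to a nonzero constant, its principal symbol $\sigma(\xi)$ at $x_{0}$ is the Fourier transform, for $\xi\neq 0$, of the bilinear form
\[
k(v)(Y,Y')=|v|^{-q}\tr\bigl(YvY'p(v)\bigr),\qquad Y,Y'\in\cP .
\]

If $\sigma$ vanished identically, then $k$ would be a polynomial. The polynomials $\tr(YvY'p(v))$ would then vanish for odd $q$ and be divisible by $|v|^{2}$ for even $q$. Lemma \ref{MonogenicLemma} would give $p=0$. Thus $\sigma\neq 0$.

Next, let $Y$ run through an orthonormal basis of $\cP$ consisting of elements $e_{I}b$, with the same elements $b$ for all $I$ of a given size. The sum $\sum_{|I|=j}e_{I}ve_{I}$ is a constant multiple of $v$, so $\sum_{Y}YvY=b_{0}v$ for some $b_{0}\in\cB$. The trace of $k(v)$ is therefore $|v|^{-q}\tr(b_{0}vp(v))$. Since $\cD p=0$, the polynomial $vp(v)$ is harmonic of positive degree, and its average over the orthogonal group is zero. It follows that $\tr\sigma$ has mean zero on the unit sphere.

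The Hermitian form $\sigma(\xi)$ thus has a positive eigenvalue for some $\xi$, with eigenvector $Y_{0}\in\cP\otimes\mathbb{C}$. Take any finite number of nonzero functions $f_{j}\in C_{c}^{\infty}(O)$ with disjoint supports close to $x_{0}$. For large $\lambda$, the form $\langle\Psi Y,Y\rangle$ is positive definite on the span of the functions $\operatorname{Re}(f_{j}e^{i\lambda\xi\cdot x}Y_{0})$.
\end{proof}

A \emph{regular zero} of a smooth map is a zero at which the differential is onto. We use the following result.

\begin{lemma}\label{RegularZeroLemma}
(Agrachev--Sachkov, \cite[\S 20.2]{AS}) Let $F:\R^{l}\rightarrow\R^{k}$ be a quadratic map. Suppose that for each nonzero linear form $J$ on $\R^{k}$, the quadratic form $J\circ F$ is positive definite on a subspace of dimension $k$. Then $F$ has a regular zero.
\end{lemma}

\begin{theorem}\label{ControlTheorem}
There are $r>0$ and a continuous family $Y(s)$ in a finite-dimensional subspace of $C_{c}^{\infty}(O,\cP)$, defined for $s\in\cE(K)$ with $|s|\leq r$, such that
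\[
\Theta(T+Y(s))=s .
\]
The potentials $Y(s)$ may be taken arbitrarily small.
\end{theorem}

\begin{proof}
Let $F$ be the quadratic map from $\ker\Phi_{1}$ to $\operatorname{coker}\Phi_{1}$ induced by $\Phi_{2}$. The space $\ker\Phi_{1}$ has finite codimension. By Lemma \ref{IndefiniteLemma} and the compactness of the unit sphere in the cokernel, $F$ satisfies the hypothesis of Lemma \ref{RegularZeroLemma} on a finite-dimensional subspace $\mathcal{Y}\subset\ker\Phi_{1}$. So $F$ has a regular zero there.

Let $\mathcal{Y}'$ be a complement of $\ker\Phi_{1}$. The map $(Y,Y')\mapsto\Phi_{1}(Y')-\Phi_{2}(Y)$ from $\mathcal{Y}\oplus\mathcal{Y}'$ to $\cE(K)$ then has a regular zero. By (\ref{Expansion}), it is the locally $C^{1}$ limit of $\varepsilon^{-2}\Theta(T+\varepsilon Y+\varepsilon^{2}Y')$ as $\varepsilon\rightarrow 0$. Hence $\Theta(T+\cdot)$ has regular zeros in $\mathcal{Y}\oplus\mathcal{Y}'$ arbitrarily near the origin. Take a local right inverse at one of them.
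\end{proof}

\section{An operator on a cylinder}\label{CylinderSection}

On the cylinder $\R\times\mathbb{T}^{q-1}$, consider for a positive integer $k$ the operator
\[
\cD+Z_{k},\qquad Z_{k}=\frac{k}{\cosh x_{1}}\,e_{1}e_{2}e_{3}.
\]
By (\ref{Gap}) and the decay of $Z_{k}$, its essential spectrum misses $(-\frac12,\frac12)$. It has analytic coefficients, so it satisfies the assumptions of Section \ref{KernelSection}.

The involution $e_{1}e_{2}e_{3}$ commutes with $e_{1}$ and $e_{2}$. On its eigenspaces, and for functions of $x_{1}$ and $x_{2}$ alone, the equation $(\cD+Z_{k})\psi=0$ reads
\[
(e_{1}\partial_{1}+e_{2}\partial_{2})\psi=\mp\frac{k}{\cosh x_{1}}\,\psi .
\]
The metric $(\cosh x_{1})^{-2}(dx_{1}^{2}+dx_{2}^{2})$ is that of the round sphere without its poles, and the antiperiodic spin structure extends over the poles. By conformal covariance, an eigenspinor $\phi$ on the sphere with eigenvalue $\mp k$ gives the $L^{2}$ solution $\psi=(\cosh x_{1})^{-1/2}\phi$. This eigenvalue has multiplicity $2k$. Hence $K^{k}=\ker(\cD+Z_{k})$ satisfies
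\[
\dim K_{\rho}^{k}\geq k\qquad\text{for all }\rho\in R.
\]

\begin{proposition}\label{LargeKernelProposition}
For each $k$ and all sufficiently large $L$, there is a potential $Z$ supported in $|x_{1}|\leq L/3$ such that
\[
\dim\ker(T_{L}+Z)_{\rho}\geq k-C\qquad\text{for all }\rho\in R,
\]
where $C$ is the constant of Lemma \ref{RankLemma}.
\end{proposition}

\begin{proof}
Apply Theorem \ref{ControlTheorem} to $\cD+Z_{k}$, with $\delta<\frac18$, to obtain a family $Y(s)$. Put $Z(s)=\chi_{L}Z_{k}+Y(s)$, where $\chi_{L}$ is a cutoff function supported in $|x_{1}|\leq L/3$ and equal to $1$ on $|x_{1}|\leq L/6$.

Consider the direct sum of $\cH$ and the $L^{2}$ space of the cylinder. It contains two copies of the sections over $|x_{1}|\leq L$. Let $\mathcal{U}$ be the orthogonal operator that rotates one copy into the other through an angle $\vartheta(x_{1})$. We take $\vartheta=\pi/2$ for $|x_{1}|\leq L/3$, $\vartheta=0$ for $|x_{1}|\geq 2L/3$, and $\vartheta'=O(1/L)$. Then
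\begin{equation}\label{Transplant}
\mathcal{U}^{\ast}\bigl((T_{L}+Z(s))\oplus\cD\bigr)\mathcal{U}
=T_{L}\oplus\bigl(\cD+Z_{k}+Y(s)\bigr)+R_{L},
\end{equation}
where $R_{L}$ is admissible and $\|R_{L}\|=O(1/L)$. Since $\cD$ is invertible, the kernel of this operator is isomorphic to $\ker(T_{L}+Z(s))$.

Compress the right side of (\ref{Transplant}) to the orthogonal complement of the range of $\Pi_{L}$. This replaces $T_{L}$ by an operator $T_{L}'$ with $|T_{L}'|\geq\frac14$. The operator $T_{L}'\oplus(\cD+Z_{k})$ has kernel $K^{k}$ and a spectral gap independent of $L$. Its map $\Theta$ therefore takes the value $s+O(1/L)$ on the compressed operator, uniformly for $|s|\leq r$. For large $L$, Brouwer's fixed point theorem gives a parameter $s$ at which this value is zero. By (\ref{KernelTheta}), the kernel of the compressed operator is then isomorphic to $K^{k}$.

The operator (\ref{Transplant}) maps that kernel into the range of $\Pi_{L}$, which has dimension at most $C$, and it preserves the components indexed by $\rho$. The estimate follows.
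\end{proof}

\section{The Realization Theorem}\label{MainSection}

\begin{theorem}\label{MainTheorem}
(Realization Theorem) In either situation (F) or (G), twisted or untwisted, suppose that the data are generically free, that $n\geq 3$, and that $q\geq 2$.
\begin{enumerate}
\item A module is isomorphic to the kernel of $D$ on $\cH$ for some geometry if and only if its index is $\ind(D)$.
\item The geometries for which this kernel is minimal form a set that is open in the $C^{1}$ topology and dense in the $C^{\infty}$ topology. In case (G), the same holds for the geometries whose kernel is minimal in all isotypical components at once.
\end{enumerate}
\end{theorem}

\begin{proof}
The condition in (1) is necessary. Let $K'$ be a module with index $\ind(D)$. Apply Proposition \ref{LargeKernelProposition} with $k\geq C+\dim K'$, and put $T=T_{L}+Z$ and $K=\ker T$. The modules $K$ and $K'$ have the same index. By Lemma \ref{ModuleLemma}, $K'\cong\ker s_{0}$ for some $s_{0}\in\cE(K)$.

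The operator $T$ equals $\cD$ on $L/3<x_{1}<L$, and it has the unique continuation property. Theorem \ref{ControlTheorem} therefore gives potentials $Y(s)$, for $|s|\leq r$, with $\Theta(T+Y(s))=s$. After scaling $s_{0}$, we may assume that $|s_{0}|<r/2$.

The operators $T+Y(s)$ differ from $D_{L}$ by potentials. By Theorem \ref{ApproximationTheorem} and the continuity of $\Theta$, there is a continuous family of geometries whose Dirac operators $D(s)$ satisfy
\[
|\Theta(D(s))-s|<r/2\qquad\text{for }|s|\leq r .
\]
The map $s\mapsto s+s_{0}-\Theta(D(s))$ sends the ball $|s|\leq r$ into itself, so it has a fixed point. At that point $\Theta(D(s))=s_{0}$, and $\ker D(s)\cong K'$ by (\ref{KernelTheta}). This proves (1).

Part (2) follows by the usual perturbation argument (compare \cite[Proposition 3.1]{Ma}). Identify the spinor bundles of two metrics by the positive square root of their ratio, and correct by the square root of the ratio of the volume densities. This identification preserves invariant sections. It makes $D:\cH^{1}\rightarrow\cH$ depend continuously on the geometry in the $C^{1}$ topology, and analytically along line segments. Thus $\dim\ker D$ is upper semicontinuous, and on a segment it takes its least value outside a finite set. By (1), any geometry can be joined by a segment to one with minimal kernel. This gives openness and density.

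In case (G), Baire's theorem gives a dense set of geometries that are minimal for every $\rho$. The set of all such geometries is open, because the Dirac operator on all of $\Gamma(S\otimes W)$ is elliptic and its kernel has the least possible dimension exactly on this set.
\end{proof}

\begin{corollary}\label{MultiplicityCorollary}
With the same hypotheses, consider the twisted case with $n$ even.
\begin{enumerate}
\item In case (G), let integers $a_{\rho}^{\pm}\geq 0$ with $a_{\rho}^{+}-a_{\rho}^{-}=\ind^{\rho}(D)$ be given for $\rho\in R$. Then for some invariant metric and connection, each $\rho\in R$ has multiplicity $a_{\rho}^{\pm}$ in $\ker D^{\pm}$. For a generic choice, $\ker D^{+}$ and $\ker D^{-}$ have no irreducible representation in common.
\item In case (F), the basic kernel and cokernel can have any two dimensions whose difference is the basic index. Generically one of them is zero.
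\end{enumerate}
\end{corollary}

\begin{proof}
For even $n$ the complex Clifford algebra has two irreducible graded modules. Their multiplicities in $(\ker D)_{\rho}$ are $a_{\rho}^{+}$ and $a_{\rho}^{-}$.
\end{proof}

\begin{remark}
The geometry constructed in part (1) of the theorem can be prescribed arbitrarily outside a small neighborhood of one principal orbit. In particular, it can be prescribed near all the singular strata.
\end{remark}

\section{Examples and Applications}\label{ExamplesSection}

\subsection{The Atiyah--Hirzebruch theorem}

If a compact connected group acts nontrivially on a closed, connected spin manifold of even dimension, then the equivariant index of the untwisted Dirac operator vanishes \cite{AH}. For nonabelian groups, Lawson and Yau explained this by constructing an invariant metric of positive scalar curvature \cite{LY}. For tori such a metric need not exist, but the vanishing still has a geometric explanation.

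\begin{theorem}
Let a nontrivial compact connected Lie group act effectively on a closed, connected spin manifold $M$ of dimension $n\geq 3$ that is not diffeomorphic to a torus. For a generic invariant metric, the space of harmonic spinors is the minimal $\Cl$-module with index $\alpha(M)$. In particular, $M$ has an invariant metric without harmonic spinors if and only if $\alpha(M)=0$, which is always so when $n\not\equiv 1,2\pmod 8$.
\end{theorem}

\begin{proof}
By the perturbation argument above, it suffices to find one such metric. If the group is nonabelian, use \cite{LY} and the Lichnerowicz formula. Otherwise it is a torus, and its principal orbits are free. Since $M$ is not a torus, $q\geq 1$.

If $q=1$, the action is not free, again because $M$ is not a torus. A nontrivial isotropy group acts freely and transitively on the normal sphere of its orbit. It cannot be a reflection, since $M$ is orientable and the group is connected. So it is a circle with a fixed component of codimension two. By \cite[Theorem 1.1]{Wi}, a central circle with this property yields an invariant metric of positive scalar curvature.

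If $q\geq 2$, pass to a double cover of the torus if necessary, and apply Theorem \ref{MainTheorem}(2). Each nontrivial real irreducible representation of a torus has complex type. Its index vanishes trivially when $n$ is odd, and by \cite{AH} when $n$ is even. So these representations do not occur in a minimal kernel. What remains is the minimal module with index $\alpha(M)$.
\end{proof}

\subsection{Killing foliations}

A Riemannian foliation is called \emph{Killing} if its Molino sheaf is constant. This holds if $M$ is simply connected, and it holds if all leaves are compact \cite{Mo}.

\begin{theorem}
Let $\mathcal{F}$ be a transversally spin Killing foliation of codimension $n\geq 3$ on a closed, connected manifold, whose leaf closures have codimension at least two. Suppose that there is a nonzero basic spinor. Then every graded $\Cl$-module representing the basic $\alpha$-invariant is the space of basic harmonic spinors of some transverse metric, and the minimal one occurs generically.
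\end{theorem}

\begin{proof}
The basic spinor is nonzero along some principal leaf closure. Near that leaf closure, gradients of basic functions and sections of the Molino sheaf provide a basic frame of $Q$. The spin structure defines a flat real line bundle relative to this frame, and the components of the spinor are basic sections of it. A nonzero component determines a basic lift of the frame to the spin structure. So the data are generically free, and Theorem \ref{MainTheorem} applies.
\end{proof}

For example, suppose also that the isotropy groups are connected and that some leaf is not closed. Gorokhovsky and Lott showed that the integer basic index is then zero \cite[Corollary 1]{GL}. If $n\not\equiv 1,2\pmod 8$, it follows that the basic Dirac operator is invertible for a generic transverse metric, while other transverse metrics give it arbitrarily large kernels.

\subsection{Necessity of the hypotheses}\label{SharpSection}

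If $q\leq 1$, the equation $D\psi=0$ on the principal stratum is an ordinary differential equation or an algebraic one. The dimension of the kernel is then bounded independently of the geometry. It is also bounded on a fixed closed surface \cite{Hi}. Thus the conditions $q\geq 2$ and $n\geq 3$ are needed in Theorem \ref{MainTheorem}(1). The next example shows that with nontrivial principal isotropy there can be invariants that the basic index does not detect.

\begin{example}
Let $H\cong(\mathbb{Z}/2)^{3}$ be the group of diagonal matrices in $G_{2}\subset SO(7)$, lifted to $\mathrm{Spin}(7)$ through $G_{2}$. It acts on $\R^{7}$ by the seven nontrivial characters, and it fixes a nonzero spinor. Let $B$ be a K3 surface, and let $\mathbb{T}^{7}\rtimes H$ act on the second factor of $B\times\mathbb{T}^{7}$. Suspending the action of a finitely generated dense subgroup gives a transversally spin Riemannian foliation with $n=11$ and $q=4$. Its basic index lies in $KO^{-11}(\mathrm{pt})=0$.

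Every transverse metric has the form $g_{B}+\sum_{j}f_{j}^{2}\,dy_{j}^{2}$, where the $f_{j}$ are functions on $B$. In the obvious local frame, the cubic term in (\ref{LocalForm}) involves only directions tangent to $B$. So the basic Dirac operator is the Dirac operator of $(B,g_{B})$ with coefficients in a fixed nonzero vector space. Since $\widehat{A}(B)=2$, every transverse metric has nonzero basic harmonic spinors.
\end{example}

\section{Appendix: Monogenic polynomials}

We identify $v\in\R^{q}$ with $\sum_{i}v_{i}e_{i}$. For a polynomial $f$ on $\R^{q}$ with values in $\mathcal{A}$, put $\cD'f=\sum_{i}(\partial_{i}f)e_{i}$. Both $\cD$ and $\cD'$ have square $-\sum_{i}\partial_{i}^{2}$. If $f$ is homogeneous of degree $m$, then
\begin{equation}\label{Commutation}
\cD'(fv)=-(q+2m)f-(\cD'f)v .
\end{equation}
For the Fischer inner product $\sum_{\alpha}\alpha!\tr(f_{\alpha}^{\ast}g_{\alpha})$, the adjoint of $f\mapsto fv$ is $-\cD'$. Hence a polynomial of the form $fv$ that is annihilated by $\cD'$ is zero.

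\begin{lemma}\label{MonogenicLemma}
Let $n\geq 3$ and $q\geq 2$. Let $p$ be a homogeneous polynomial of degree $m\geq 1$ on $\R^{q}$, with values in the odd part of $\mathcal{A}$, such that $\cD p=0$ and $p(v)^{\ast}=p(-v)$. If $\tr(YvY'p(v))$ is divisible by $|v|^{2}$ for all $Y,Y'\in\cP$, then $p=0$.
\end{lemma}

\begin{proof}
Extend the involution and the trace complex linearly. Let $v=a+ib\neq 0$ be a complex null vector, so that $a,b\in\R^{q}$ are orthogonal and of equal length. By hypothesis, the symmetric part of the odd element $vY'p(v)$ vanishes. That is,
\[
vY'p(v)=(-1)^{m}p(v)Y'v .
\]
Multiplying on the left by $v$ gives $vp(v)Y'v=0$. Choose a unit vector $c\in\R^{n}$ orthogonal to $a$ and $b$. The element $Y'=abc$ of $\cP$ is invertible and commutes with $v$, so $vp(v)v=0$.

The polynomial $vpv$ thus vanishes on the null cone. Since $|v|^{2}$ has no repeated factor, $vpv=|v|^{2}f$ for some polynomial $f$. Hence $h=vp$ equals $-fv$.

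The polynomial $h$ is harmonic, because $\cD p=0$. Taking adjoints in $\cD p=0$ gives $\cD'p=0$, so that $\cD'h=\sum_{i\leq q}e_{i}pe_{i}$. Put
\[
h_{1}=-\frac{1}{q+2m}\,\cD'h .
\]
Then $\cD'h_{1}=0$, and (\ref{Commutation}) shows that $\cD'$ annihilates $h-h_{1}v=-(f+h_{1})v$. Therefore $vp=h_{1}v$. For real unit vectors $v$ we conclude that
\[
|p(v)|=|h_{1}(v)|\leq\frac{q}{q+2m}\,|p(v)| ,
\]
and so $p=0$.
\end{proof}

\end{document}
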